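\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\fA}{\mathfrak A}\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}
\newcommand{\bk}{\mathbf k}\newcommand{\bt}{\mathbf t}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Corr}{\operatorname{Corr}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
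\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Crepant resolution for relative Gromov--Witten theory]{The crepant resolution conjecture for relative and logarithmic Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the crepant resolution conjecture for relative and logarithmic Gromov--Witten theory, in all genera and with arbitrary insertions. The target is any quasi-projective hard Lefschetz orbifold with a projective crepant resolution, and the boundary is any simple normal crossing divisor whose components are pulled back from the coarse space. The result is an identity of torus-equivariant virtual cycles on the moduli space of logarithmic maps to the singular coarse space. As a special case we obtain the correspondence for all $r$-point functions of $[\bC^2/\bZ_{n+1}]\times C$, for every curve $C$, extending a theorem of Zhou and Zong.
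\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A variety $X$ with Gorenstein quotient singularities is the coarse space of an orbifold $\cX$, and it may also have a crepant resolution $Y$. Ruan \cite{Ru} proposed that $\cX$ and $Y$ have equivalent Gromov--Witten theories. Bryan and Graber \cite{BG} made this precise for hard Lefschetz orbifolds: the potentials should agree after a linear change of variables, an analytic continuation, and a specialization of the exceptional degree variables to roots of unity.

The absolute conjecture has been verified for many geometries. For $[\bC^2/\bZ_{n+1}]$ see \cite{CCIT} in genus zero and \cite{Zh,BCR} in all genera. Type $D$ is treated in \cite{Hu,BM}, and the statement about cohomology rings in all $ADE$ types in \cite{LP}. There are all-genus results for toric targets \cite{CI,Ros}, for $\operatorname{Sym}^m\bC^2$ \cite{PT}, and for symmetric products of projective surfaces in exceptional curve classes \cite{Nes}.

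The degeneration formula calls for a version of the conjecture for pairs. Zhou and Zong \cite{ZZ} studied it for $[\bC^2/\bZ_{n+1}]\times\bP^1$ and its resolution $\cA_n\times\bP^1$, relative to fibers. Using the double ramification cycle, they matched the $3$-point functions in which one relative insertion is the identity or a divisor. Their extension to other insertions assumes the generation conjecture of Maulik and Oblomkov \cite{MO}. In this paper we prove the relative conjecture for hard Lefschetz orbifolds of any dimension, and we allow the components of the boundary to meet.

\subsection{Summary of results}

Let $\cX$ be a connected smooth separated DM stack over $\bC$, with trivial generic stabilizer and quasi-projective coarse space $X$. We assume that $\cX$ is \emph{Gorenstein} (stabilizers act with determinant one) and \emph{hard Lefschetz} ($\age\gamma=\age\gamma^{-1}$ for all stabilizer elements). Let $\pi:Y\to X$ be a projective crepant resolution. Let $D_1,\dots,D_r$ be effective Cartier divisors on $X$ whose preimages in $\cX$ are smooth and meet transversally, and put $D=\sum D_j$. Let $T$ be a torus acting on $X$ and preserving each $D_j$. Both $D$ and $T$ may be trivial.

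A \emph{type} consists of a genus $g$, a curve class $d$ on $X$, and contact orders $\mu_1,\dots,\mu_\ell\in\bZ_{\ge0}^r$ with sum $(D_j\cdot d)_j$. We require $\ell\ge1$, and $2g-2+\ell>0$ if $d=0$. A marking with $\mu_i=0$ is non-relative. Let $M$ be the moduli space of stable logarithmic maps of this type to the singular pair $(X,D)$ \cite{AC,GS}.

For a stack $V$ over $X$, let $V_i$ be the preimage of $\bigcap_{\mu_{ij}>0}D_j$. For $V=Y$ or $\cX$ and $a_i\in H^*_{\orb,T}(V_i)$, we cap the logarithmic virtual class of $V$ with the insertions $a_i$ and push it forward to $M$. The result is a class $\langle a_1,\dots,a_\ell\rangle^V_\beta$ in the equivariant Borel--Moore homology of $M$. If $M^T$ is proper, its integral is the usual invariant.

Let $\fe\subset H^2_T(Y)$ be the span of the exceptional divisors, and let $\ff\subset H^2_{\orb,T}(\cX)$ be the span of the twisted sectors of age one. For $y\in\fe_\bC$ and $x\in\ff_\bC$, set
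\begin{align*}
Z^Y(a_1,\dots,a_\ell\mid y)&=\sum_{\pi_*\beta=d}e^{y\cdot\beta}\langle a_1,\dots,a_\ell\rangle^Y_\beta,\\
Z^\cX(a_1,\dots,a_\ell\mid x)&=\sum_{k\ge0}\frac1{k!}\langle a_1,\dots,a_\ell,x,\dots,x\rangle^\cX_d ,
\end{align*}
where the $k$ extra markings are non-relative. The \emph{large radius limit} is the limit in which $-\operatorname{Re}y$ goes to infinity in a fixed $\pi$-ample direction.

\begin{theorem}[Relative GW crepant resolution]\label{main}
There are a complex linear combination $L$ of irreducible components of $Y\times_XI\cX$, a class $B\in\fe_\bQ$, and a path in $\fe_\bC$ from the large radius limit to $2\pi iB$, with the following properties.
\begin{enumerate}[1)]
\item As a correspondence, $L$ has degree zero, is the diagonal over the smooth locus of $X$, and has its transpose as inverse. It induces graded isomorphisms $H^*_{\orb,T}(\cX_i)\cong H_T^*(Y_i)$ extending $\pi^*$.
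\item For every type and all insertions, $Z^\cX$ converges near $x=0$, and $Z^Y$ converges near the large radius limit and continues analytically along the path. After this continuation,
$$Z^Y(La_1,\dots,La_\ell\mid 2\pi iB+Lx)=Z^\cX(a_1,\dots,a_\ell\mid x)\quad\text{in }H^{BM,T}_*(M,\bC).$$
\end{enumerate}
\end{theorem}

The identity may be capped with any cohomology class on $M$, such as its $\psi$-classes or Hodge classes. Since $X$ need not be compact, the theorem covers orbifold local curves with transversal $ADE$ singularities and arbitrary normal bundle, relative to fibers. For $D=0$ it is a cycle-level form of the conjecture of \cite{BG} in all genera. (Depending on the basis of $H_2(Y)$, the factor $e^{2\pi iB\cdot\beta}$ also multiplies non-exceptional degree variables by roots of unity.)

In general we claim neither a closed formula for $L$ nor the rationality of $Z^Y$. In the geometry of \cite{ZZ} both are available. Let $\zeta^{1/2}=e^{\pi i/(n+1)}$, let $e_0,\dots,e_n$ be the sectors of $[\bC^2/\bZ_{n+1}]$, and let $\omega_j\in\fe$ be dual to the exceptional curves $E_j\subset\cA_n$. Put $s_j=e^{y\cdot E_j}$. The change of variables of \cite{ZZ} is
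\begin{equation}\label{cov}
\Phi(e_0)=1,\qquad\Phi(e_a)=\frac{\zeta^{a/2}-\zeta^{-a/2}}{n+1}\sum_{j=1}^n\zeta^{aj}\omega_j\quad(a\neq0),\qquad s_j=\zeta\,e^{\Phi(x)\cdot E_j}.
\end{equation}

\begin{theorem}[All $r$-point functions]\label{An}
Let $C$ be a smooth projective curve with $r\ge1$ distinct points, and let $\overline\mu^1,\dots,\overline\mu^r$ be arbitrary $\bZ_{n+1}$-weighted partitions of $m>0$. In each genus $g$, the $(\bC^*)^2$-equivariant series of $\cA_n\times C$ relative to the $r$ fibers is rational in $s_1,\dots,s_n$. With the chain of curves $E_j$ numbered from the appropriate end, \eqref{cov} gives
$$Z_g(\cA_n\times C)_{\Phi\overline\mu^1,\dots,\Phi\overline\mu^r}=Z_g([\bC^2/\bZ_{n+1}]\times C)_{\overline\mu^1,\dots,\overline\mu^r}.$$
\end{theorem}

To prove Theorem \ref{main}, we place $Y$ and $\cX$ at the two ends of a $\bC^*$-action on an orbifold $W\to X$ with general fiber $\bP^1$. Localization splits the theory of $W$ into blocks indexed by the fixed components. The blocks of $Y$ and $\cX$ belong to the two roots of the quantum relation $p(p-\lambda)=Q$ of $\bP^1$, so they are Galois conjugate. A patching argument turns this conjugation into an analytic continuation.

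A boundary adds the difficulty that logarithmic virtual classes do not split at nodes through the cohomology of the target. We therefore never cut the logarithmic curve. We sum only over rational curves contracted by $W\to X$, and record them as correspondences over $X$, which can be inserted at a logarithmic node. The hard Lefschetz condition becomes a dimension bound on these correspondences.

The space $W$ is a birational cobordism in the sense of W\l odarczyk \cite{Wl}. The resummation of localization graphs adapts arguments of Givental \cite{Giv} and Coates--Givental--Tseng \cite{CGT}. Master spaces and spectral decompositions were applied to the birational geometry of quantum cohomology in \cite{Iri,KKPY}; compare also the transport of all-genus constraints to projective bundles in \cite{OAI}. The role of the hard Lefschetz condition was explained in \cite{CIT}. Quantum corrections are treated as correspondences in \cite{BMO}, and we use the approach to relative theory through a universal target from \cite{ACW,AMW,AW}.

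Section 2 sets up correspondences, relative virtual classes and the master space. Section 3 contains the localization formula, and Section 4 the Galois conjugation. Theorem \ref{main} is proved in Section 5 and Theorem \ref{An} in Section 6.

\section{Geometry}

Degrees and dimensions are complex, $N=\dim X$, and $U$ is the smooth locus of $X$. We assume $U\ne X$. Homology is Borel--Moore homology with rational coefficients. All groups are $T$-equivariant, and we drop $T$ from the notation. They are computed on a fixed finite-dimensional approximation to the Borel construction, and so are finite-dimensional; the approximation is enlarged in Section 5. Orbifold virtual classes are normalized so that the splitting axiom holds with the pairing of the inertia stack \cite[\S6]{AGV}. The $\psi$-classes are those of the coarse curve.

\subsection{Hard Lefschetz orbifolds}

Since $X$ is $\bQ$-factorial, there is an effective exceptional divisor $E$ with $-E$ $\pi$-ample. After passing to a multiple, $Y$ is the blow-up of $\cI=\pi_*\cO(-E)$, and $\cI\cO_Y=\cO(-E)$.

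\begin{lemma}\label{local}
The map $\pi$ is semismall, and is an isomorphism over $U$. \'Etale locally at a point with stabilizer $\Gamma$ and fixed space $\bC^j$, we have $X=\bC^{N-j}/\Gamma\times\bC^j$, where $\cI$ comes from a homogeneous ideal on the first factor and $D$ consists of coordinate hyperplanes of the second.
\end{lemma}

\begin{proof}
A smooth variety has no nontrivial crepant resolution. By the McKay correspondence \cite{DL}, the fiber over our point has Hodge--Deligne polynomial $\sum_{[\gamma]}(uv)^{\age\gamma}$. The hard Lefschetz condition says that $2\age\gamma$ is the codimension of the fixed space of $\gamma$. So the fiber has dimension at most $(N-j)/2$.

Local equations of the components of $D$ are invariant and have independent differentials, so they are part of a system of linearizing coordinates. The ideal $\cI$ is defined by lower bounds on the crepant valuations. These are the monomial valuations of the elements of age one \cite{IR}, and they are preserved by scaling and by translations along $\bC^j$.
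\end{proof}

Each of the exceptional divisors $E_1,\dots,E_h$ therefore lies over a stratum of codimension two. The transversal \emph{slice} to such a stratum is $\bC^2/\Gamma$ with $\Gamma\subset SL_2$. We write $Y_\Gamma,\cX_\Gamma,\fe_\Gamma,\ff_\Gamma$ for the objects attached to a slice. Restriction embeds $\fe$ in the sum of the $\fe_\Gamma$. Note that $\fe$ and $\ff$ are exactly the classes of degree one that vanish over $U$.

\subsection{Correspondences}

The divisors $D_j$ define a map $X\to\fA:=[\bC^r/(\bC^*)^r]$. A \emph{target} is a DM stack $V$, proper over $X$ and with coarse space projective over $X$, such that $V\to\fA$ is smooth. Then $IV\to\fA$ is also smooth. By Lemma \ref{local}, $Y$ and $\cX$ are targets. Set
$$\Corr(V,V')=H_{\mathrm{even}}(IV'\times_XIV).$$
Correspondences compose by convolution \cite[\S2.7]{CG}, and they give $H^*(X)$-linear maps $H^*_\orb(V)\to H^*_\orb(V')$. The \emph{degree} of a correspondence is its shift of the orbifold grading. The transpose $c^t$ exchanges the factors and inverts the sectors.

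\begin{lemma}\label{positive}
For $V,V'\in\{Y,\cX\}$, the space $\Corr(V,V')$ has no part of negative degree. Its degree zero part $\Corr^0$ has a basis consisting of irreducible components of $IV'\times_XIV$, and is independent of $T$.
\end{lemma}

\begin{proof}
A sector of age $a$ has dimension $N-2a$. Hence a class of dimension $k$ between sectors of dimensions $N_1$ and $N_2$ has degree $\frac12(N_1+N_2)-k$. Both sectors are semismall over their images in $X$, so their fiber product has dimension at most $\frac12(N_1+N_2)$.
\end{proof}

The stack $IV'\times_XIV$ is closed in the \emph{smooth} stack $IV'\times_\fA IV$. By Poincar\'e duality, a correspondence is thus a cohomology class with supports on $IV'\times_\fA IV$. Convolution can be computed in $IV''\times_\fA IV'\times_\fA IV$, because this is the transversal preimage of the diagonal of $IV'$ in $(IV''\times_\fA IV')\times(IV'\times_\fA IV)$. Pulling back along the strata of $\fA$, we find that correspondences act on all the spaces $H^*_\orb(V_i)$, compatibly with composition and degree.

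\subsection{Relative stable maps}\label{relmaps}

Fix a type. Let $\fM$ be the smooth Artin stack of $\ell$-pointed prestable curves of genus $g$ whose components are labelled by effective classes on $X$ with sum $d$, the components with label $0$ being stable \cite{Cos}. Let $\fM(\fA)$ parameterize such curves with a map to $\fA$ of degree $(D_j\cdot d')_j$ on each component with label $d'$. Let $\fL$ be the stack of basic logarithmic enhancements of these maps with contact orders $\mu$. It is proper and representable over $\fM(\fA)$. It is logarithmically smooth, and the \emph{nondegenerate} maps, whose domain is smooth and meets the boundary only at the markings, are dense in it \cite{AW}. We have $M=\fL\times_{\fM(\fA)}\Mbar_{g,\ell}(X,d)$.

Let $V$ be a target and let $\beta$ lie over $d$. A map to $\fA$ is a collection of line bundles with sections, and these descend along the contraction of rational curves on which they have degree zero. This gives morphisms
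$$\Mbar_{g,\ell+k}(V,\beta)\longrightarrow\fM^{tw}\times_\fM\fM(\fA)\longrightarrow\fM(\fA),$$
where $\fM^{tw}$ is the stack of labelled twisted prestable curves with $\ell+k$ markings. The first has the perfect obstruction theory given by $R\Gamma(f^*T_{V/\fA})$. The second is a base change of a flat morphism between smooth stacks.

We give mapping stacks and fiber products their natural derived structures. The composite is then quasi-smooth, and its virtual pullback is functorial and commutes with base change and proper pushforward \cite{Man,Kh}. The logarithmic virtual class is the virtual pullback of $[\fL]$ to $\fL\times_{\fM(\fA)}\Mbar_{g,\ell+k}(V,\beta)$. This stack is proper over $M$, and its $i$-th marking evaluates to $IV_i$.

\begin{remark}\label{compare}
This gives the usual invariants, by the comparison argument of \cite{AMW}. The logarithmic class of \cite{AC,GS}, and for smooth $D$ the relative classes of J. Li and of Abramovich--Fantechi \cite{AF}, are virtual pullbacks from universal stacks of maps to $\fA$ or its expansions \cite{ACW,AMW,AW}. Each of these stacks is proper over the stack of maps to $\fA$ and contains the nondegenerate maps as a dense open substack. By flatness the same is true of $\fM^{tw}\times_\fM\fL$. Costello's pushforward formula \cite{Cos,HW} identifies the invariants. For an orbifold whose boundary components meet, we take the construction above as the definition.
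\end{remark}

From now on we replace $\fL$ by a resolution of singularities. This does not change any class on $M$.

\subsection{Master space}

\begin{proposition}\label{master}
There is a target $W$ with a birational $T\times\bC^*$-equivariant map to $X\times\bP^1$, where $\bC^*$ acts on $\bP^1$, with the following properties.
\begin{enumerate}[a)]
\item Over $U$ it is $U\times\bP^1$, and over $\bP^1\setminus0$ it is $\cX\times(\bP^1\setminus0)$.
\item The closure of $U\times0$ is $Y$. It has the total space of $\cO_Y(-E)$ as an open neighborhood.
\item Over each local model of Lemma \ref{local}, $W=W_\Gamma\times\bC^j$, and scaling lifts to $W_\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi$ be the coordinate at $0\in\bP^1$, and let $W_0$ be the normalized blow-up of $\cI+(\xi)$ in $X\times\bP^1$. The charts $\Spec\cO_X[\cI/f][\xi/f]$, for $f\in\cI$, glue to the total space of $\cO_Y(-E)$. Let $W^\circ\subset W_0$ be the union of this open set with $X\times(\bP^1\setminus0)$. We must extend its canonical orbifold structure; see \cite{KO} for related modifications.

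Put $H=GL_{N+1}$. Let $\mathcal P$ be the pushforward to $W_0$ of the structure sheaf of the frame bundle of the smooth locus. Its $H$-isotypic components are coherent reflexive sheaves, and $\mathcal P^H=\cO_{W_0}$. Over $W^\circ$, $\Spec\mathcal P$ is the frame bundle of the canonical orbifold, so finitely many isotypic components generate $\mathcal P$ there. Let $\mathcal P'$ be the $\cO_{W_0}$-algebra that they generate. Then $[\Spec\mathcal P'/H]\to W_0$ is a good moduli space, which is the canonical orbifold over $W^\circ$.

The canonical reduction of stabilizers \cite{ER} replaces this stack by a DM stack with finite inertia, whose coarse space is projective over $W_0$, and does not change it over $W^\circ$. Let $W$ be the functorial resolution of the result. Then a) and b) hold.

All steps commute with \'etale base change on $X$ and with group actions preserving $\cI$. Over a local model, the result is thus equivariant for scaling and for translations along $\bC^j$. This gives c), which implies that $W\to\fA$ is smooth.
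\end{proof}

Let $F$ be the $\bC^*$-fixed locus, taken as usual for a finite cover of $\bC^*$. It is a target. Two of its components are
$$V_+=Y,\qquad V_-=\cX,$$
with normal weights $\pm\lambda$, where $\lambda$ is the equivariant parameter. We call them the \emph{ends} of $W$.

Choose a divisor $A$ on $W$, supported over $0\in\bP^1$ and ample over $X$. Then $A|_\cX=0$ and $A|_Y=\nu\lambda+A'$, with $\nu>0$ and $A'\in\fe$. Any other component of $F$ has normal weights of both signs, so it is joined to each end by a chain of orbits. The weight of $A$ on it is therefore strictly between $0$ and $\nu$.

Let $\widetilde E_i$ be a positive multiple of the closure of the preimage of $E_i$ in $\cO_Y(-E)$. We take $A$ and the $\widetilde E_i$ to be Cartier on the coarse space. The $\widetilde E_i$ lift $\fe$ to classes on $W$ that vanish on $\cX$. The sectors of $W$ that extend the age one sectors of $\cX$ lift $\ff$ to classes that vanish on $Y$. In this way we regard $\fe\oplus\ff$ as a space of equivariant classes on $W$, all vanishing over $U$.

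\section{Relative Gromov--Witten theory of the master space}

Put $\bk=\bQ(u_1,\dots,u_h)$ and
$$\Lambda=\bk[\lambda][[\eps]],\qquad\widehat\Lambda=\bk[\lambda^{\pm1}][[\eps]],\qquad K=\operatorname{Frac}\Lambda,\qquad\widehat K=\bk(\lambda)((\eps)).$$
Curves in $W$ and in $F$ are counted with the weight $q^\beta=\eps^{A\cdot\beta}\prod_iu_i^{\widetilde E_i\cdot\beta}$. For fixed $d$, only finitely many effective classes have $A\cdot\beta$ below a given bound. A curve is \emph{vertical} if it has genus zero and is contracted in $X$.

Let $\cE=\Corr(F,F)$, graded using ages in $W$. This is a finite-dimensional algebra. By the localization theorem,
$$H^*_{\orb,\bC^*}(W_i)[\lambda^{-1}]=H^*_\orb(F_i)[\lambda^{\pm1}],\qquad\Corr_{\bC^*}(W,W)[\lambda^{-1}]=\cE[\lambda^{\pm1}].$$
The second map restricts a class to $IF\times IF$ and divides by the Euler class $\mathrm{Eu}$ of $IF\subset IW$ on the source factor. It is an isomorphism of graded algebras. We write $c^*$ for the anti-involution of $\cE[\lambda^{\pm1}]$ induced by transposition on $W$.

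\subsection{Correlators on graphs}

Let $G$ be the dual graph of a curve in $\fM$. There is a gluing map $\fM_G=\prod_v\fM_v\to\fM$, where $\fM_v$ is the analogue of $\fM$ for the vertex $v$. Put $\fL_G=\fL\times_\fM\fM_G$ and
$$\Mbar_G(V)=\fL_G\times_{\prod_v\fM_v(\fA)}\prod_v\Mbar_{g_v,\ell_v+k_v}(V,\beta_v).$$
This stack is quasi-smooth. Its points are logarithmic maps to $\fA$ together with a lift to $V$ on each piece of the domain. The lifts need not agree at the nodes, and each edge $e$ gives an evaluation map to $IV\times_\fA IV$. The closed substack on which all edges evaluate to $IV\times_XIV$ is proper over $M$.

\begin{definition}
Let $\bt(z)$ be a power series with even coefficients in $H^*_\orb(V)$, divisible by $\eps$, which we call the \emph{background}. For $a_i(z)\in H^*_\orb(V_i)[[z]]$ and $c_e(z,w)\in\Corr(V,V)[[z,w]]$, define the class $\Omega^{V,\bt}_G(a;c)$ as follows. Cap the virtual class of $\Mbar_G(V)$ with $a_i(\bar\psi)$ at the legs, with the classes with supports $c_e(\bar\psi,\bar\psi')$ at the edges, and with $\bt(\psi)$ at the extra markings. Push forward to $M$, and sum over all $k_v,\beta_v$ with weights $\prod_vq^{\beta_v}/k_v!$. Here $\bar\psi$ denotes a cotangent class pulled back from $\fM_G$.
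\end{definition}

The classes $\bar\psi$ are nilpotent on $M\times_\fM\fM_G$, so only finitely many coefficients of $a_i$ and $c_e$ matter. For $V=W$ we work $\bC^*$-equivariantly. For $V=F$ we always use the \emph{twisted} theory: each vertex carries the inverse equivariant Euler class of $R\Gamma(f^*N_{F/W})$, and each edge insertion is multiplied by $\mathrm{Eu}$ on its source factor. The correlators of $W$ and of $F$ are then $\widehat K$-multilinear forms on the same spaces.

\begin{lemma}\label{glue}
Let $\mathcal T$ be a quasi-smooth moduli stack of vertical curves, proper over $X$, with two markings evaluating to $IV$. Let $c$ be the correspondence defined by its virtual class capped with some integrand.
\begin{enumerate}[a)]
\item Attaching $\mathcal T$ at a leg or half-edge, and moving the insertion to the free marking of $\mathcal T$, has the effect of applying $c$ to that insertion.
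\item Joining the two halves of an edge by $\mathcal T$ has the effect of inserting $c$ at that edge.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertical curve maps constantly to $\fA$, also in the derived sense, since $H^1(\cO)=0$. It therefore does not affect $\fL_G$. The glued stacks are the derived fiber products of $\Mbar_G(V)$ and $\mathcal T$ over $IV$ in case a), and over $IV\times_\fA IV$ in case b). Both bases are smooth, so the virtual class of the fiber product is the refined intersection of the two virtual classes. Now apply the projection formula.
\end{proof}

Call $R\in\cE\otimes\widehat K[[z]]$ \emph{unitary} if $R(-z)^*R(z)=1$. In that case put
$$\mathsf V_R(z,w)=\frac{1-R^{-1}(z)R^{-1}(w)^*}{z+w}.$$
Givental's action on a collection $\Omega=(\Omega_G)$ is
$$(R\circ\Omega)_G(a;c)=\sum_{G'\to G}\frac1{|\operatorname{Aut}(G'/G)|}\,\Omega_{G'}\big(R^{-1}a_i\,;\,R^{-1}(z)c_eR^{-1}(w)^*,\ \mathsf V_R\big).$$
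The finite sum is over contractions $G'\to G$, and $\mathsf V_R$ is inserted at the contracted edges. We have $R_1\circ(R_2\circ\Omega)=(R_1R_2)\circ\Omega$. Indeed, a new edge is created in one of the two steps, and
$$\mathsf V_{R_1R_2}=\mathsf V_{R_2}+R_2^{-1}(z)\,\mathsf V_{R_1}R_2^{-1}(w)^*.$$

\subsection{$2$-point functions}

Let $V=W$ or $F$, with a background $\tau$ independent of $z$. Double brackets denote sums over vertical curves in this background. We regard them as correspondences, by pushing forward along two of the evaluation maps. Define the quantum product $v\star$ as usual, and define $S_\tau(z)$ by
$$(S_\tau(z)a,b)=(a,b)+\Big\langle\!\!\Big\langle\frac a{z-\psi},b\Big\rangle\!\!\Big\rangle .$$
Here and below, $a$ and $b$ are placeholders for the two sides of a correspondence.

The standard genus zero identities \cite{Giv} follow from identities of virtual cycles, so they hold for correspondences:
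\begin{equation}\label{twopt}
\Big\langle\!\!\Big\langle\frac a{z-\psi},\frac b{w-\psi}\Big\rangle\!\!\Big\rangle=\Big(a,\frac{S(z)^*S(w)-1}{z+w}\,b\Big),\qquad S(-z)^*S(z)=1,\qquad z\,\partial_vS=(v\star)S.
\end{equation}
Let $\partial=z\partial_z+\lambda\partial_\lambda+\deg$, where $\deg$ is the grading of $\cE$ or of $H^*_\orb(F)$. Combining the last identity with the divisor equation and with the dimension formula, we get
\begin{equation}\label{ode}
\begin{aligned}
z\eps\partial_\eps S&=\mathsf aS-SA,&\mathsf a&=(A+\eps\partial_\eps\tau)\star,\\
z\,\partial S&=S\,c_1(W)-\mathsf eS,\qquad&\mathsf e&=(c_1(W)+\tau-\partial\tau)\star .
\end{aligned}
\end{equation}

Now let $V=F$. Then each $\eps$-coefficient of $S$ is a polynomial in $1/z$. The difference $\psi-\bar\psi$ at a marking is the divisor on which that marking lies on a vertical tail contracted by stabilization. Lemma \ref{glue}a) therefore gives the rule of Kontsevich and Manin \cite{KM} at every leg and half-edge:
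\begin{equation}\label{KM}
\text{an insertion } f(\psi)\text{ may be replaced by }[Sf]_+(\bar\psi).
\end{equation}
Here $[\ ]_+$ discards negative powers of $z$. Taking a residue in $w$ in \eqref{twopt}, we also have
\begin{equation}\label{residue}
(b,f(-z))+\Big\langle\!\!\Big\langle\frac b{z-\psi},f(\psi)\Big\rangle\!\!\Big\rangle=\big(S(z)b,[Sf]_+(-z)\big).
\end{equation}

\begin{lemma}\label{DW}
For a background $\bt(z)$ on $F$, there is a unique $\sigma\in\eps\widehat\Lambda\otimes H_\orb^*(F)$ such that $\mathsf s(z)=[S_\sigma(\bt-\sigma)]_+$ vanishes at $z=0$.
\begin{enumerate}[a)]
\item The vertical $2$-point functions in the backgrounds $\bt$ and $\sigma$ agree.
\item $\Omega^{F,\bt}$ is computed in the background $\sigma$ by adding any number of unordered markings that carry $\mathsf s(\bar\psi)$. For these markings, $\bar\psi$ comes from the stabilization that retains them.
\end{enumerate}
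\end{lemma}

\begin{proof}
The equation $\sigma=[S_\sigma\bt]_+(0)$ is solved by $\eps$-adic iteration. Write $\bt=\sigma+(\bt-\sigma)$ and apply \eqref{KM} at the markings that carry $\bt-\sigma$. This gives b). A vertical $2$-point term with $k\ge1$ such markings contains a product of $k$ divisor classes from $\Mbar_{0,k+2}$, and so vanishes. This gives a).
\end{proof}

\subsection{Localization}

\begin{proposition}\label{loc}
Let $\tau\in\eps\Lambda\otimes(\fe\oplus\ff)$. There are a background $\bt$ on $F$ and a unitary $R\in1+\eps\,\cE\otimes\widehat\Lambda[[z]]$ such that, with $\sigma$ as in Lemma \ref{DW},
$$\Omega^{W,\tau}=R\circ\Omega^{F,\bt},\qquad S^W_\tau=R\,S^F_\sigma .$$
In the second formula, each $\eps$-coefficient of $S^W_\tau$ is a rational function of $z$, expanded at $z=0$.

The data $\bt,\sigma,R$ do not depend on the type. They commute with \'etale base change on $X$ and with taking the product of $W\to X$ by a smooth variety. Every term of $\sigma-\tau|_F$ contains the weight of a nonconstant vertical curve.
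\end{proposition}

\begin{proof}
We apply virtual localization \cite{GP,AKLPR} to $\Mbar_G(W)$.

\smallskip
a) \emph{Fixed loci.} The domain of a fixed stable map consists of \emph{vertices}, the maximal connected subcurves mapping to $F$, and \emph{links}, the connected components of the closure of the rest. A link is a chain of rational curves covering orbit closures, so it is vertical. Each of its two ends is free, marked, or attached to a vertex.

The smoothing parameter of a node between a link and a vertex has nonzero weight. This decomposition is therefore locally constant on the fixed locus. In particular, links form open and closed parts of the fixed loci of vertical moduli spaces, and we need no further description of them. Up to graph automorphisms, each part of the fixed locus is a fiber product of spaces of vertices and links. By the normalization sequence, its inverse normal Euler class is the product of the twisting classes of the vertices, the inverse normal Euler classes of the links, and a factor $\mathrm{Eu}/(-\psi-\psi')$ for each attaching node.

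The group $\bC^*$ acts trivially on $\fL_G$ and on the $\fM_v(\fA)$. So the fixed locus of $\Mbar_G(W)$, with its derived structure and virtual normal bundle, is the base change of the one just described.

\smallskip
b) \emph{Stabilization.} Forget the extra markings and stabilize the map to $X$. This removes vertical trees. It also contracts chains made of links and of vertical vertices with two remaining special points. The surviving vertices form a graph $G'$ with a contraction to $G$, and the map to $\fM_G$ factors through $\fM_{G'}$. The derived base change to $\fL_G$ is thus a base change to $\fL_{G'}$. It is obtained from $\Mbar_{G'}(F)$ by attaching the trees and chains, and the classes $\bar\psi$ restrict to those of $\fM_{G'}$.

We now sum the trees and chains by Lemma \ref{glue}. Let $\bt(z)$ be $\tau|_F$ plus the sum of all trees attached through a link to a point with $\psi=z$. Let $\mathsf L(z)$ be $1$ plus the sum of all chains that start at a marking and end with a link attached to such a point. Let $\mathsf E(z,w)$ be the sum of all chains that are attached through links at both ends. Vertices inside trees and chains carry the background $\bt$. These sums converge $\eps$-adically.

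Then $\Omega^W_G$ is a sum over $G'\to G$ of correlators of $F$ in the background $\bt$, with $\mathsf L(\psi)$ applied at the legs and old half-edges, and with $\mathsf E(\psi,\psi')$ at the new edges. By \eqref{KM} and Lemma \ref{DW}a), these may be replaced by the following series in $\bar\psi$, where $S^F=S^F_\sigma$:
$$R^{-1}(z):=[S^F(z)\mathsf L(z)]_+,\qquad\mathsf V(z,w):=[S^F(z)\mathsf E(z,w)S^F(w)^*]_{++}.$$

\smallskip
c) \emph{The legs.} Localize $(S^W(z)b,a)$. If the marking carrying $b$ is the end of a link, the factor $1/(z-\psi)$ is the attaching factor for a point with $\psi'=-z$. These terms, together with $(b,a)$, sum to $(b,\mathsf L(-z)a)$. The terms in which this marking lies on a vertex sum to $\langle\!\langle b/(z-\psi),\mathsf L(\psi)a\rangle\!\rangle^F$. By \eqref{residue},
$$S^W(z)^*=S^F(z)^*R^{-1}(-z).$$
Both $S^W$ and $S^F$ satisfy the second identity of \eqref{twopt}. Hence $S^W=RS^F$, and $R$ is unitary.

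\smallskip
d) \emph{The edges.} Localize the $2$-point function \eqref{twopt} of $W$. The terms with both markings on one vertex give the $2$-point function of $F$. To the other terms we apply the argument of c) at both markings. This gives
$$\frac{S^W(z)^*S^W(w)-1}{z+w}=\frac{S^F(z)^*S^F(w)-1}{z+w}+S^F(z)^*\,\mathsf V(-z,-w)\,S^F(w).$$
Substituting $S^W=RS^F$, we obtain $\mathsf V=\mathsf V_R$.

\smallskip
Finally, $\bt,\sigma,R$ are built from moduli spaces of vertical curves, which have the stated base change properties. Without links we would have $\bt=\sigma=\tau|_F$, which proves the last assertion.
\end{proof}

Let $\mathsf a_W,\mathsf e_W$ and $\mathsf a_F,\mathsf e_F$ be the operators of \eqref{ode} for $(W,\tau)$ and $(F,\sigma)$. The proposition gives
\begin{equation}\label{Rode}
z\eps\partial_\eps R=\mathsf a_WR-R\,\mathsf a_F,\qquad z\,\partial R=R\,\mathsf e_F-\mathsf e_WR.
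\end{equation}

The coefficients of $R$ have poles of unbounded order at $\lambda=0$. The theory of $W$, in contrast, is defined by proper pushforward without inverting $\lambda$, and $\Corr_{\bC^*}(W,W)$ is finitely generated over $\bQ[\lambda]$. Therefore
\begin{equation}\label{overK}
\Omega^{W,\tau},\ \mathsf a_W\text{ and }\mathsf e_W\text{ are defined over }K.
\end{equation}

\section{Comparison of the two ends}

\subsection{Leading terms}

From now on, degrees do not count $\lambda$. Let $1_\pm\in\cE$ be the idempotents of the ends $V_\pm$. Over $U$, the data of Proposition \ref{loc} are those of $\bP^1$ in the background $0$. In particular, the degree one parts $\sigma^1_\pm$ of $\sigma|_{V_\pm}$ lie in $\fe\otimes\widehat\Lambda$ and $\ff\otimes\widehat\Lambda$ respectively.

\begin{lemma}\label{tau}
There is a unique $\tau\in\eps\Lambda\otimes(\fe\oplus\ff)$ for which $\sigma^1_+$ and $\sigma^1_-$ contain only negative powers of $\lambda$.
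\end{lemma}

\begin{proof}
By the last assertion of Proposition \ref{loc}, $(\sigma_+^1,\sigma_-^1)=\tau+f(\tau)$, where $f$ is an $\eps$-adic contraction. We must solve $\tau=-f(\tau)_{\ge0}$, where the subscript keeps the nonnegative powers of $\lambda$. This equation has a unique solution.
\end{proof}

Fix this $\tau$, and set
\begin{equation}\label{ypm}
y_+=\sum_i(\log u_i)\widetilde E_i|_Y+(\log\eps)A'+(\log\lambda)E+\sigma^1_+,\qquad y_-=\sigma_-^1 .
\end{equation}
The logarithms are formal, and $e^{y_+\cdot\beta}=q^\beta\lambda^{E\cdot\beta}e^{\sigma^1_+\cdot\beta}$. Put
$$Z_+(a_1,\dots,a_\ell)=Z^Y(a_1,\dots,a_\ell\mid y_+),\qquad Z_-(a_1,\dots,a_\ell)=Z^\cX(a_1,\dots,a_\ell\mid y_-).$$

We need some constants of $\bP^1$. Its quantum cohomology is generated by the class $[0]$, with eigenvalues
$$p_\pm=\tfrac\lambda2\Big(1\pm\sqrt{1+4Q/\lambda^2}\Big),\qquad Q=\eps^\nu .$$
These are the roots of $p(p-\lambda)=Q$. The corresponding idempotents have square norms $1/(2p_\pm-\lambda)$.

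Let $(1-\rho_\pm)z$ be the term of $\mathsf s(z)|_{V_\pm}$ that is a multiple of $z\cdot1$. By the dilaton equation, inserting it any number of times multiplies a one-vertex correlator by $\rho_\pm^{2-2g-\ell}$. Proposition \ref{loc} for $\bP^1$, in genus zero with three markings, then says that $a\mapsto\rho_\pm^{-1}(R(0)^{-1}a)|_{V_\pm}$ is the character with $[0]\mapsto p_\pm$. Since $R(0)$ is orthogonal, its idempotent has square norm $\pm\rho_\pm^2/\lambda$. Also, $[0]/\lambda$ is the unit class of the fixed point $0$. Hence
\begin{equation}\label{P1}
\pm\lambda\rho_\pm^{-2}=2p_\pm-\lambda,\qquad1_\pm R(0)^{-1}1_+\big|_U=\rho_\pm p_\pm/\lambda .
\end{equation}

Define
$$J_\pm(z)=1_\pm R(z)^{-1}1_+\in\Corr(Y,V_\pm)\otimes\widehat K[[z]],$$
and write the degree zero part of $J_\pm(0)$ as $(\rho_\pm p_\pm/\lambda)\phi_\pm$. Then $\phi_\pm$ is the identity over $U$.

\begin{lemma}\label{leading}
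Fix a sign. Let $R'$ be unitary with $R'(0)=R(0)$, and suppose that $P_0=R'1_\pm R'^{-1}$ is independent of $z$. Let $v_i\in H^*(Y_i)$ be homogeneous. For the graph with one vertex and no edges, the component of $(R'\circ\Omega^{F,\bt})(P_0v_1,\dots,P_0v_\ell)$ in dimension
\begin{equation}\label{vd}
\dim\fL+(1-g)N+(c_1(X)-D)\cdot d-\sum\deg v_i
\end{equation}
is $(2p_\pm-\lambda)^{g-1}(p_\pm/\lambda)^\ell\,Z_\pm(\phi_\pm v_1,\dots,\phi_\pm v_\ell)$.
\end{lemma}

\begin{proof}
The legs carry $1_\pm R'^{-1}(\bar\psi)1_+v_i$, and $\mathsf V_{R'}$ commutes with $1_\pm$. The graphs are connected and have a leg, so all vertices map to $V_\pm$.

Expand by Lemma \ref{DW}b). The degree zero part of $\sigma$ contributes nothing, by the string equation. Both ends are crepant over $X$, so the dimension of a term is obtained from \eqref{vd} by subtracting the following numbers, where powers of $\bar\psi$ count toward the degree:
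\begin{itemize}
\item the degree of the correspondence applied at each leg;
\item $\deg c+1$ for each edge insertion $c$;
\item $\deg t-1$ for each extra insertion $t$ taken from $\sigma$ or $\mathsf s$;
\item the degree of the term taken from the twisting classes.
\end{itemize}
All of these are nonnegative by Lemma \ref{positive}, and the second is positive. So only the graph without edges contributes.

In its contribution, the legs carry $(\rho_\pm p_\pm/\lambda)\phi_\pm v_i$, and the extra markings carry $\sigma^1_\pm$ or $(1-\rho_\pm)\bar\psi$. The twisting class reduces to $\lambda^{g-1+E\cdot\beta}$ on $Y$ and to $(-\lambda)^{g-1}$ on $\cX$. The divisor and dilaton equations, with \eqref{P1}, give the formula.
\end{proof}

\subsection{Galois conjugation}

Let $K_\infty\subset\widehat K$ be the fraction field of $\bk[\lambda^{-1}]_{(\lambda^{-1})}[[\eps]]$, and let $\kappa=\bk((\eps))$. Expansion at $\lambda=\infty$ embeds $K_\infty$ in $\kappa((\lambda^{-1}))$. We use the intersection and factorization theorems of Harbater and Hartmann \cite[\S4]{HH}, for the projective line over $\bk[[\eps]]$ and the decomposition $\mathbb A^1\cup\{\infty\}$ of its closed fiber:
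\begin{equation}\label{patch}
K\cap K_\infty=\kappa(\lambda),\qquad GL_m(\widehat K)=GL_m(K_\infty)\,GL_m(K)\quad\text{for all }m.
\end{equation}

The elements $p_\pm$ lie in $K_\infty$ but not in $\kappa(\lambda)$. So they do not lie in $K$, and
$$K'=K[p]/(p^2-\lambda p-Q)$$
is a field. It has two embeddings $p\mapsto p_\pm$ in $\widehat K$, which commute with $\partial_\lambda$ and $\partial_\eps$. We call $f_+$ and $f_-$ \emph{conjugate} if they are the two images of one element of $K'$. The same word applies coefficientwise to vectors and to series in $z$.

\begin{lemma}\label{proj}
The idempotents $P_\pm(z)=R\,1_\pm R^{-1}$ are conjugate.
\end{lemma}

\begin{proof}
By \eqref{Rode}, $\mathsf a_W=R(0)\mathsf a_FR(0)^{-1}$. The element $\mathsf a_F$ is block diagonal for the components of $F$. On $V_\pm$ it is a scalar plus terms of positive degree, by the dimension count above. Restriction to $U$ shows that the scalar is $\nu p_\pm$. On any component, the eigenvalues are congruent modulo $\eps$ to $\lambda$ times the weight of $A$, and the weights $\nu$ and $0$ occur only at the ends. Hence $P_\pm(0)$ is the spectral projector of $\mathsf a_W$ for the eigenvalue $\nu p_\pm$. By \eqref{overK}, these two projectors are conjugate.

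Write $P_\pm=\sum P_kz^k$. The relation $P_\pm^2=P_\pm$ and \eqref{Rode} give
$$P_k-P_0P_k-P_kP_0=\sum_{0<j<k}P_jP_{k-j},\qquad[\mathsf a_W,P_k]=\eps\partial_\eps P_{k-1}.$$
The first equation determines the diagonal blocks of $P_k$ with respect to $P_0$. The second determines the off-diagonal blocks, on which $\operatorname{ad}\mathsf a_W$ is invertible. By induction, this recursion takes place over $K'$.
\end{proof}

We write $P(z)=P_0+O(z)$ for the resulting element of $\cE\otimes K'[[z]]$.

\begin{proposition}\label{conj}
The correspondences $\phi_\pm$ are invertible, and each of the following pairs is conjugate:
$$Z_\pm(\phi_\pm v_1,\dots,\phi_\pm v_\ell),\qquad\phi_\pm^{-1}\partial_\lambda\phi_\pm,\qquad\phi_\pm^{-1}\partial_\lambda y_\pm,\qquad\phi_\pm^t\phi_\pm .$$
\end{proposition}

\begin{proof}
The elements $1_+P_01_+$ and $P_01_+P_0$ are invertible in the algebras with units $1_+$ and $P_0$. Since $K'$ is a field, this can be checked under $p\mapsto p_+$, where $P_0\equiv1_+$ modulo $\eps$. With $J'_\pm=1_+R1_\pm$, we have
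$$J'_\pm J_\pm=1_+P_\pm1_+,\qquad J_\pm J_\pm'=R^{-1}(P_\pm1_+P_\pm)R.$$
So $J_\pm$ is invertible for both signs. By Lemma \ref{positive}, so is $\phi_\pm$.

\smallskip
a) Put $C_1=PP_0+(1-P)(1-P_0)$ and $C=C_1\cdot\big(C_1(-z)^*C_1(z)\big)^{-1/2}$. Both are $1+O(z)$ and are defined over $K'$. We have $C_1P_0=PC_1$ and $P(-z)^*=P(z)$, so the factor in parentheses commutes with $P_0$. Hence $C$ is unitary and $CP_0C^{-1}=P$.

By \eqref{overK}, $C^{-1}\circ\Omega^{W,\tau}$ is defined over $K'$. Its two images are $(C_\pm^{-1}R)\circ\Omega^{F,\bt}$. Lemma \ref{leading} applies with $R'=C_\pm^{-1}R$, and its scalar factors are conjugate. This proves the claim for the first pair.

\smallskip
b) By \eqref{Rode}, $z\,\partial J_\pm+\mathsf e_FJ_\pm=1_\pm R^{-1}\mathsf e_W1_+$. Therefore
$$zJ_\pm^{-1}\partial J_\pm+J_\pm^{-1}\mathsf e_FJ_\pm=(1_+P_\pm1_+)^{-1}\,1_+P_\pm\mathsf e_W1_+ ,$$
and the right sides are conjugate. On $V_\pm$, the operator $\mathsf e_F$ is a scalar, plus a term $\mathsf e^1_\pm$ of degree one, plus terms of higher degree.

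The degree zero part of the coefficient of $z$ on the left is thus $\lambda\phi_\pm^{-1}\partial_\lambda\phi_\pm$ plus a scalar. That scalar is the restriction to $U$ of this degree zero part. So the second pair is conjugate.

The degree one part of the coefficient of $z^0$ is $\phi_\pm^{-1}\mathsf e_\pm^1\phi_\pm$. We have $c_1(W)|_Y=c_1(X)-E+\lambda$ and $c_1(W)|_\cX=c_1(X)-\lambda$, so
$$\mathsf e^1_\pm(1)=c_1(X)-\lambda\partial_\lambda y_\pm .$$
Since $\phi_\pm$ fixes $1$ and $c_1(X)$, the third pair is conjugate.

\smallskip
c) The elements $J_\pm(0)^*J_\pm(0)=1_+P_\pm(0)1_+$ are conjugate. Their degree zero parts are scalar multiples of $\phi_\pm^t\phi_\pm$, and the scalars are again the restrictions to $U$. So the last pair is conjugate.
\end{proof}

\subsection{Rational functions}

The field $\kappa(p)\subset K'$, where $\lambda=p-Q/p$, is the function field of a projective line. The points $p=\infty$ and $p=0$ both lie over $\lambda=\infty$, and $\lambda^{-1}$ is a coordinate at each. The embeddings $p\mapsto p_\pm$ are the Laurent expansions at these two points.

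\begin{proposition}\label{rational}
There are invertible $\chi_\pm\in\Corr^0(Y,V_\pm)\otimes\kappa[[\lambda^{-1}]]$ such that each of the pairs
$$Z_\pm(\chi_\pm v_1,\dots,\chi_\pm v_\ell),\qquad\chi_\pm^{-1}d\chi_\pm,\qquad\chi_\pm^{-1}dy_\pm,\qquad\chi_\pm^t\chi_\pm,\qquad\chi_\pm|_U$$
consists of the expansions at $p=\infty$ and $p=0$ of a single rational function, or rational $1$-form, in $p$ over $\kappa$.
\end{proposition}

\begin{proof}
Let $\mathcal B_\pm=\Corr^0(Y,V_\pm)$. Consider the pairs $(\phi_+c_+,\phi_-c_-)$, where $c_\pm\in\mathcal B_+\otimes\widehat K$ are conjugate. They form a $K$-structure $\mathcal V$ on $(\mathcal B_+\oplus\mathcal B_-)\otimes\widehat K$, because $K'\otimes_K\widehat K=\widehat K\times\widehat K$.

By the factorization in \eqref{patch}, $\mathcal V$ has a basis with coordinates in $K_\infty$. The $\kappa(\lambda)$-span of this basis is dense in $(\mathcal B_+\oplus\mathcal B_-)\otimes\kappa((\lambda^{-1}))$. Both $\mathcal B_\pm$ contain invertible elements, since they do over $\widehat K$. We may therefore choose $(\chi_+,\chi_-)$ in this span, regular and invertible at $\lambda=\infty$.

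The listed pairs are conjugate by Proposition \ref{conj}. They also have coordinates in $K_\infty$. For $Z_\pm$ and $dy_\pm$ this follows from Lemma \ref{tau}, since $E\cdot\beta$ is bounded above for fixed $d$. Finally, if $f,f'\in K$ and both elements $f+f'p_\pm$ lie in $K_\infty$, then $f,f'\in K\cap K_\infty=\kappa(\lambda)$.
\end{proof}

For fixed $d$, each value of $E\cdot\beta$ is taken by finitely many effective classes. So the expansion of $Z_\pm$ in $\kappa((\lambda^{-1}))$ is obtained by substituting \eqref{ypm} termwise. The series $\phi_\pm$ and $y_\pm$ can be computed non-equivariantly. We may thus use the same $\chi_\pm$ for all types and all approximations to the Borel construction.

\begin{remark}\label{weights}
So far we have not used that the divisors $\widetilde E_i$ in the weight $q^\beta$ form a basis of $\fe$. They may be replaced by any integral combinations of such divisors. We shall need this on slices.
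\end{remark}

\section{Analytic continuation and Crepant Resolution Conjecture}

\subsection{The change of variables}\label{change}

The field $\kappa$ has the cardinality of the continuum, so it embeds in $\bC$. Let $u^0$ be the image of $u=(u_1,\dots,u_h)$. We lift this embedding to a ring homomorphism from $\kappa$ to the ring $\bC\{u-u^0\}$ of convergent series. To do so, choose a transcendence basis containing the $u_i$ and $\eps$. Send the $u_i$ to the coordinate functions and the other basis elements to constants, and extend by Hensel's lemma. Nonzero elements of $\kappa$ become units. Each rational function of Proposition \ref{rational} now depends holomorphically on $u$ near $u^0$.

The series $\chi_\pm$ solve a linear differential equation $d\chi=\chi\varpi$, where $\varpi$ is a rational form, regular at $p=\infty$ and $p=0$. So they converge. Since $dy_\pm=\chi_\pm\theta$ for a rational form $\theta$, the series $\sigma^1_\pm$ converge too. Fix branches of the logarithms in \eqref{ypm}.

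Choose a path $\Pi$ from $p=\infty$ to $p=0$. We require its interior to avoid, at $u=u^0$, the poles of all the rational functions of Proposition \ref{rational}, for $X$ and for its slices. This excludes countably many points. Let $\chi(u,p)$ and $y(u,p)$ be the continuations of $\chi_+$ and $y_+$ along $\Pi$. The Jacobian $\det(\partial y/\partial u)$ is nonzero near $p=\infty$, so we may also assume that it has no zero in the interior of $\Pi$.

Write $x(u,p)=y_-$, so that $x(u,0)=0$. Near $p=0$, the differential equations give
\begin{equation}\label{Lb}
\chi=L(u)\chi_-,\qquad y=b(u)+L(u)x,
\end{equation}
with $L(u)\in\Corr^0(\cX,Y)_\bC$ invertible and $b(u)\in\fe_\bC$. The last two pairs of Proposition \ref{rational} show that $L^tL=1$ and that $L$ is the identity over $U$. In particular, $L$ maps $\ff_\bC$ isomorphically onto $\fe_\bC$.

\subsection{Surface singularities}

Let $\Gamma\subset SL_2$ be finite and nontrivial, and let $T=\bC^*$ act on $\bC^2$ by scaling, with parameter $t$. Let $\mathsf C^Y_y$ and $\mathsf C^\cX_x$ be the genus zero $3$-point functions of $Y_\Gamma$ and $\cX_\Gamma$, viewed as cubic forms on $\fe_\Gamma$ and $\ff_\Gamma$. By Bryan and Gholampour \cite{BGh},
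\begin{equation}\label{ADE}
\mathsf C^Y_y(v,v,v)=t\sum_{\alpha>0}(\alpha\cdot v)^3\,\frac{1+e^{\alpha\cdot y}}{1-e^{\alpha\cdot y}},
\end{equation}
where $\alpha$ runs over the positive roots in $H_2(Y_\Gamma)$.

\begin{definition}
A \emph{McKay pair} is a point $b\in\fe_{\Gamma,\bC}$ at which $\mathsf C^Y$ is regular, together with an isometry $L:\ff_{\Gamma,\bC}\to\fe_{\Gamma,\bC}$ such that $L^*\mathsf C^Y_{b+Lx}=\mathsf C^\cX_x$ as power series in $x$.
\end{definition}

For cyclic $\Gamma$, the genus zero crepant resolution theorem \cite[Appendix A]{CCIT} says that \eqref{cov} defines a McKay pair.

\begin{lemma}\label{unique}
Any two McKay pairs differ by a map $y\mapsto wy+2\pi i\eta$, where $w$ is an automorphism of the root system and $\eta$ is in the weight lattice.
\end{lemma}

\begin{proof}
The affine map $y\mapsto b'+L'L^{-1}(y-b)$ preserves the meromorphic tensor \eqref{ADE}. It therefore permutes the polar hyperplanes $\alpha\cdot y\in2\pi i\bZ$. Its linear part is an isometry that permutes the lines spanned by roots, so it permutes the roots. The image of $0$ lies on a polar hyperplane for every root.
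\end{proof}

\begin{lemma}\label{slice}
For general $X$, the class $b(u)$ of \eqref{Lb} is a constant $b$, and its restriction to each slice belongs to a McKay pair. The map $(u,p)\mapsto x$ has generic rank $h=\dim\ff$.
\end{lemma}

\begin{proof}
First let $X=\bC^2/\Gamma$, with any weights as in Remark \ref{weights}. Apply Proposition \ref{rational} in genus zero with $k+3$ markings. The continuation of the $k$-th derivative of \eqref{ADE}, pulled back by $L(u)$, is then holomorphic at $p=0$. Its expansion there is the $k$-th derivative of $\mathsf C^\cX$ at $x(u,p)$.

For large $k$, the forms $(\alpha\cdot v)^{k+3}$ are linearly independent. So each summand of this derivative of \eqref{ADE} stays bounded as $p\to0$, and $b(u^0)$ lies on no polar hyperplane. Setting $p=0$ for every $k$, we find that $(b(u),L(u))$ is a McKay pair. By Lemma \ref{unique}, it is independent of $u$.

For general $X$, give the master space $W_\Gamma$ of a slice the weights restricted from $W$. By Propositions \ref{master}c) and \ref{loc}, its series $\tau$ and $y_\pm$ are the restrictions of those of $W$. Restriction commutes with analytic continuation. Near $p=0$ we thus have
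$$y|_{Y_\Gamma}=b_\Gamma+L_\Gamma(x|_{\cX_\Gamma})$$
for a constant McKay pair $(b_\Gamma,L_\Gamma)$. Since $\fe$ embeds in the sum of the $\fe_\Gamma$, the class $b$ is constant and $y$ is a function of $x$. As $y$ has generic rank $h$, so does $x$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $L=L(u^0)$ and $B=b/2\pi i$, and take the path $y(u^0,\Pi)$. Part 1) was proved in Section \ref{change}.

Fix a type. For classes $v_i\in H^*(Y_i)$, let $\widetilde Z(v)$ be the rational multilinear form of Proposition \ref{rational}, evaluated on $\chi^{-1}v_1,\dots,\chi^{-1}v_\ell$. It is a holomorphic function of $(u,p)$ near $\{u^0\}\times\Pi$, apart from a possible pole at $p=\infty$. Its formal expansions are
\begin{equation}\label{ends}
Z^Y(v\mid y(u,p))\ \text{ at }p=\infty,\qquad Z^\cX(L(u)^{-1}v\mid x(u,p))\ \text{ at }p=0 .
\end{equation}

\smallskip
a) \emph{Convergence on $Y$.} Near $p=\infty$, use the coordinates $y'=y-(\log\lambda)E$ and $\lambda^{-1}$. The first expansion becomes $\sum_k\lambda^{-k}Z_k(y')$, where $Z_k$ is the finite sum of the terms with $E\cdot\beta=-k$. Since $-E$ is $\pi$-ample and $d$ is fixed, $Z_k$ is a Laurent polynomial of degree $O(k)$ in the exponentials of the coordinates of $y'$. Cauchy's estimate bounds $Z_k$ exponentially in $k$ on a fixed polydisc. Its coefficients are therefore bounded exponentially in $k$, and $Z^Y$ converges near the large radius limit.

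\smallskip
b) \emph{Continuation.} The relation $d\widetilde Z\wedge dy_1\wedge\dots\wedge dy_h=0$ holds near $p=\infty$, and hence along $\Pi$. The map $(u,p)\mapsto y$ is a submersion along the interior of $\Pi$. So $\widetilde Z$ is locally a holomorphic function of $y$ there, and these functions continue $Z^Y$.

\smallskip
c) \emph{Convergence on $\cX$.} By \eqref{ends}, $Z^\cX(a\mid x(u,p))$ converges for all $a$. A theorem of Eakin and Harris \cite{EH} states that a formal series in $h$ variables converges if its composite with a holomorphic germ of generic rank $h$, vanishing at the origin, converges. By Lemma \ref{slice}, $Z^\cX$ converges.

\smallskip
d) \emph{The identity.} A derivative of $Z^Y$ along $\fe$, or of $Z^\cX$ along $\ff$, is the pushforward to $M$ of a series of the same kind with more non-relative markings. So \eqref{ends} applies to all derivatives. Take $u=u^0$ and $p\in\Pi$ near $0$. Then the continuation of $Z^Y(La\mid y)$ and the function $Z^\cX(a\mid L^{-1}(y-b))$ have the same Taylor series at $y(u^0,p)$. The second function is holomorphic at $b$. This proves 2), on every approximation to the Borel construction and hence equivariantly.

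\smallskip
e) \emph{Roots of unity.} It remains to show that $B$ is rational. By Lemmas \ref{unique} and \ref{slice}, it suffices to find, for each $\Gamma\subset SL_2$, one McKay pair with $b\in2\pi i\,\fe_{\Gamma,\bQ}$. For cyclic groups we have \eqref{cov}. So the theorem is proved when all slices are of type $A$.

A noncyclic $\Gamma$ contains $-1$. Put $\overline\Gamma=\Gamma/\{\pm1\}$ and $\cY=[T^*\bP^1/\overline\Gamma]$. We pass from $Y_\Gamma$ to $\cX_\Gamma$ through $\cY$.

The coarse space of $\cY$ has three singular points of type $A$, and its minimal resolution is $Y_\Gamma$. Apply the theorem to it, and sum over the degree. We get a rational class $B_1$ and a correspondence $L_1$. They identify the genus zero series of $\cY$ with the restrictions of $\mathsf C^Y$ and its derivatives to the line $2\pi iB_1+\bC\eta$, where $\eta\in\fe_{\Gamma,\bQ}$ is the pullback of the zero section.

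Next, $\overline\Gamma$ acts on the master space $W_{\{\pm1\}}$. The quotient is a master space over $\bC^2/\Gamma$ with ends $\cY$ and $\cX_\Gamma$. Choose $E$, $A$ and $\widetilde E_1$ invariant, and divisible enough to be Cartier on the coarse quotients. Sections 3, 4 and \ref{change} apply to this space, with the lines $\fe$ and $\ff$ of the $A_1$ singularity, for two reasons. First, Lemma \ref{positive} holds for the Gorenstein orbifold surface $\cY$, with the same proof. Second, a genus zero curve with trivial $\overline\Gamma$-monodromy at all markings but one lifts to $W_{\{\pm1\}}$, so $\tau$ and $y_\pm$ are the same as for $A_1$.

In particular, the endpoint $b_0$ of the continuation is that of $A_1$, so $b_0\in2\pi i\bQ\eta$. By Proposition \ref{rational} and \eqref{Lb}, the genus zero series of $\cY$ tend there to the invariants of $\cX_\Gamma$ at $x=0$, under a correspondence $L_0$. As in Lemma \ref{slice}, $\mathsf C^Y$ is then regular at $2\pi iB_1+b_0$. Thus $(2\pi iB_1+b_0,\,L_1L_0)$ is a McKay pair of the required kind. \qed

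\section{Crepant resolution for $[\bC^2/\bZ_{n+1}]\times C$}

\begin{proof}[Proof of Theorem \ref{An}]
Let $\Gamma=\bZ_{n+1}$, $X=\bC^2/\Gamma\times C$ and $T=(\bC^*)^2$. Let $D$ be the union of the $r$ fibers, and let $d=m[C]$. The fixed locus $M^T$ is proper. By Remark \ref{compare}, the two series in the theorem are the localized integrals of $Z^Y$ and $Z^\cX$, up to the same factor $\prod|\operatorname{Aut}\mu^i|^{-1}$.

We use the master space $W_\Gamma\times C$. Then $L$ and $B$ are pulled back from the surface, where they form a McKay pair. By Lemma \ref{unique}, this pair differs from \eqref{cov} by a translation and an automorphism of the root system. The translation does not change the $s_j$. After reversing the numbering of the $E_j$ if necessary, the automorphism lies in the Weyl group $S_{n+1}$. It remains to see that the series of $\cA_n\times C$ are rational in $s$, and invariant when $S_{n+1}$ acts on $y$ and on the insertions at once.

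Write $s_j=\xi_j/\xi_{j-1}$ with $\prod_{j=0}^n\xi_j=1$, so that $S_{n+1}$ permutes the $\xi_j$. We use the one-dimensional mirror theorem for $\cA_n$ \cite[\S\S5--6]{BCR}. Up to the convention for $t_1$ and $t_2$, it identifies the equivariant quantum cohomology with the Jacobian ring of
$$(n+1)t_1\log\xi-(t_1+t_2)\sum_{j=0}^n\log(\xi-\xi_j).$$
It also identifies Givental's $R$-matrix with the stationary phase expansion of the associated Euler integrals, up to a scalar series independent of $s$ and of the critical point.

Givental's formula \cite{Giv} expresses the Gromov--Witten classes of $\cA_n$ on $\Mbar_{g,\ell}$ as finite graph sums in these data, symmetric in the critical points. The function above is symmetric in the $\xi_j$. So these classes are rational in $s$ and $S_{n+1}$-equivariant. By the product formula \cite{LQ}, the relative invariants of $\cA_n\times C$ are their integrals against the relative classes of $C$. (If $2g-2+\ell\le0$, first add a marking by the divisor equation for $C$.) This proves the theorem. The disconnected series without contracted components are polynomials in the connected ones, so they agree as well.
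\end{proof}

\begin{remark}
Theorem \ref{An} sums over all classes $\beta\in H_2(\cA_n)$, including $\beta=0$. In case 2) of \cite[Theorem 1.1]{ZZ} the terms with $\beta=0$ are omitted, but they are needed to match the constant terms. For example, take $n=m=1$, $g=0$, $C=\bP^1$ and three twisted insertions. The orbifold series vanishes at $x=0$ for monodromy reasons. The terms with $\beta\ne0$ sum to a nonzero multiple of $(t_1+t_2)s/(1-s)$, which does not vanish at $s=-1$ and is cancelled there by the classical term; compare \cite[\S3.2]{BG}.
\end{remark}

\end{document}
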